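\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\dA{{\rm A}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\gal{\operatorname{Gal}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\bV{\mathbb{V}}
\newcommand\bW{\mathbb{W}}
\newcommand\bH{\mathbb{H}}
\newcommand\bM{\mathbb{M}}
\newcommand\bL{\mathbb{L}}
\newcommand\bE{\mathbb{E}}
\newcommand\bI{\mathbb{I}}
\newcommand\cA{\mathcal{A}}
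\newcommand\cJ{\mathcal{J}}
\newcommand\cY{\mathcal{Y}}
\newcommand\eps{\epsilon}

\begin{document}

\title{Tautological rings on Jacobian varieties up to the Bloch--Beilinson bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an abelian variety defined over a field $k$ of transcendence degree $t$ over $\Q$, Beauville's decomposition is expected to stop at level $t+1$. We determine the relations between tautological cycles, modulo algebraic equivalence, up to and including this level in two situations. For any finite subset of $\PP^1(\CC)$ with $t$ moduli, we compute this part of Beauville's ring for all sufficiently large covers branched over it. For any finite group $G$, we show that in these levels the only relations valid in Richez's ring for all $G$-curves over $\overline{k}$ are the formal ones. In particular, the component $C_{(t+1)}$ of a curve can be nonzero in transcendence degree $t$.
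\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless another ground field is mentioned, and curves are smooth, projective and connected. For an abelian variety $X$, we write $\dA(X)$ for its cycles with rational coefficients modulo algebraic equivalence. By a theorem of Beauville \cite{Be86}, the group of cycles of dimension $d$ is the direct sum of the subspaces
\[
\dA_d(X)_{(s)}=\{x\in \dA_d(X) \mid m_*x=m^{2d+s}x \text{ for all } m\in\Z\}.
\]
We call $s$ the \emph{level}. A curve $C$ with Jacobian $J$ defines a class $C=\sum_{s\geq0}C_{(s)}$ in $\dA_1(J)$. The $C_{(s)}$ generate Beauville's tautological ring $R(C;J)$ for the Pontryagin product. Their Fourier transforms $\pm N^{s+1}(w)$ generate it for the intersection product, and $N^1(w)=\theta$ \cite{Be04}. When a finite group $G$ acts faithfully on $C$, we call $C$ a \emph{$G$-curve}. Richez \cite[Theorem 1]{Ri} showed that the Pontryagin algebra $R_G(C;J)$ generated by all $\pi_*C_{(s)}$ with $\pi\in\Z[G]$ is again closed under the intersection product. He left open the problem of finding the relations between these generators.

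For $R(C;J)$, relations come from the genus (Polishchuk \cite{Po}, see also \cite{Mo}) and from special linear systems (Colombo and van Geemen \cite{CvG}). They should also come from the field of definition, because the conjectures of Bloch and Beilinson \cite{Bei87,Ja94} predict:
\begin{equation}\tag{BB}\label{BB}
\text{if $X$ is defined over a field of transcendence degree $t$, then $\dA(X)_{(s)}=0$ for $s>t+1$.}
\end{equation}
In the other direction, $C_{(1)}$ is nonzero for a very general curve of genus at least $3$ \cite{Ce}, and for some curves over number fields (see \cite{Bl}, and \cite{SS} for recent work). Fakhruddin \cite{Fa} showed that $C_{(2)}\neq0$ for a very general curve of genus at least $11$. Voisin \cite{Vo}, using a family introduced by Ikeda \cite{Ik}, proved that $C_{(s)}\neq0$ for a very general plane curve of degree $s+3$. For non-vanishing modulo rational equivalence, see also \cite{Dr}. The infinitesimal invariants used in level $s\geq2$ need at least $s$ parameters, so they cannot reach the last level allowed by \eqref{BB}. Cycles in the kernel of the Abel--Jacobi map are known over small fields \cite{GGP,RS}, but those constructions do not concern the classes $C_{(s)}$. Our aim is to treat all polynomial relations between tautological classes in the whole range $s\leq t+1$. None of our proofs uses \eqref{BB}.

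In \S\ref{sec:prelim} we reduce the study of relations to a multilinear statement, and in \S\ref{sec:fermat} we study certain cycles attached to abelian covers of the line. These are applied to Beauville's ring in \S\ref{sec:R}. Let $S\subset\PP^1(\CC)$ be a finite set with at least three points, normalized so as to contain $0,1,\infty$. We say that $S$ \emph{has $t$ moduli} if its other points generate a field of transcendence degree $t$.

\begin{theorem}\label{thm:belyi}
Let $S$ be any such set, with $t$ moduli. There is a finite cover $X\to\PP^1$, unramified outside $S$, with the following property. If $C$ is any curve dominating $X$, of genus $g$, and if $0\leq s\leq t+1$, then the classes
\[
\theta^a\cdot N^{\mu_1+1}(w)\cdots N^{\mu_l+1}(w),\qquad \mu_1\geq\dots\geq\mu_l\geq1,\quad \sum\mu_i=s,\quad 0\leq a\leq g-s-2l,
\]
form a basis of $R(C;J)_{(s)}$, and Polishchuk's relations are the only relations of level $s$. In particular $C_{(t+1)}\neq0$.
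\end{theorem}

If $C$ is itself unramified outside $S$, it is defined over a field of transcendence degree $t$. According to \eqref{BB}, the theorem then describes the whole ring $R(C;J)$. For instance, $C_{(2)}\neq0$ for all sufficiently large covers branched over $\{0,1,\infty,b\}$ when $b$ is transcendental, whereas $C_{(2)}$ should vanish for all such covers when $b$ is algebraic.

In \S\ref{sec:RG} we turn to $G$-curves. Here $\Z[G]$ denotes the abstract group ring. The class $\pi_*C_{(s)}$ is a homogeneous polynomial of degree $s+2$ in $\pi$, and it does not change when $\pi$ is multiplied on the right by an element of $G$. These \emph{formal relations} give a surjective morphism of algebras, for the Pontryagin product,
\[
\Psi_C\colon U_G:=\Sym\Big(\bigoplus_{s\geq0}\big(\Sym^{s+2}\Q[G]\big)_G\Big)\longrightarrow R_G(C;J),\qquad \pi^{s+2}\mapsto\pi_*C_{(s)}.
\]
The subscript $G$ denotes coinvariants, and the $s$-th summand has dimension $1$ and level $s$.

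\begin{theorem}\label{thm:G}
Let $G$ be a finite group, let $d,t\geq0$, and let $k\subset\CC$ be an algebraically closed field of transcendence degree at least $t$. There is a $G$-curve $C$ defined over $k$ such that $\Psi_C$ is bijective in all dimensions $\leq d$ and all levels $\leq t+1$.
\end{theorem}

This answers the universal form of Richez's problem. Over $\CC$, the formal relations are the only ones satisfied by all $G$-curves. Over a field of transcendence degree $t$ the same holds up to level $t+1$, and \eqref{BB} predicts that everything vanishes beyond. We also obtain:

\begin{corollary}\label{cor:generic}
Given $G$ and $n$, there is an integer $h_0$ with the following property. For a very general $G$-curve $C$ of any topological type with $g(C/G)\geq h_0$, the map $\Psi_C$ is bijective in all dimensions and levels $\leq n$.
\end{corollary}

The last result concerns explicit curves whose automorphism group is large compared with their genus.

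\begin{theorem}\label{thm:fermat}
Let $s\geq1$ and let $S$ be a set of $s+3$ points with $s$ moduli. For a prime $N$, let $Y\to\PP^1$ be the maximal abelian cover of exponent $N$ unramified outside $S$, with group $G\simeq(\Z/N)^{s+2}$. As $N\to\infty$, the parts of dimension $1$ and level $s$ of $R_G(Y;J(Y))$ and of $U_G$ both have rank
\[
\big(1+O(1/N)\big)\,\frac{|G|^{s+1}}{(s+2)!}.
\]
\end{theorem}

Let us describe the method. Following Ikeda and Voisin, we use a family of covers of the line with $s$ parameters and a very simple variation of Hodge structure. We then give one parameter an algebraic value by Hilbert's irreducibility theorem, as in \cite{Te,GGP}. The difficulty is that an algebraic equivalence over the resulting subfamily need not deform, and nothing is known about the curve parametrizing it. We overcome this by choosing an eigenspace of the automorphism group which has two prescribed Galois conjugates. The Hodge numbers of one conjugate force the algebraic equivalence to be homologically trivial on its total space. Those of the other show that it cannot account for the Abel--Jacobi class of our cycle.

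\section{Preliminaries}\label{sec:prelim}

\subsection{Multilinear components}\label{subsec:multi}

Let $A$ be the fibre product of abelian schemes $A_1,\dots,A_n$ over a smooth quasi-projective base. Apply the decomposition of Deninger and Murre \cite{DeMu} to $A$, viewed as an abelian scheme over the product of any $n-1$ factors. It shows that the operator $(m_1,\dots,m_n)_*$ on $\CH(A)_\Q$ is a polynomial in $(m_1,\dots,m_n)\in\Z^n$ whose coefficients are orthogonal projectors. The coefficient of $m_1\cdots m_n$ is the projector onto the \emph{multilinear part}. By interpolation it is a rational combination of push-forwards by isogenies. It therefore commutes with base change and acts on cohomology.

It follows that $v_*z$ is polynomial in $v$ when $v$ runs through a lattice of homomorphisms $A\to A'$: factor $\sum_{i=1}^r m_iv_i$ through $A^r$. In particular, on the multilinear part, $(v_1\times\dots\times v_n)_*$ is additive in each $v_i$.

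Let $X$ be a curve with Jacobian $J$. For a finite set $I$, let $\Delta_I(X)\in\dA_1(J^I)$ be the multilinear part of the class of the diagonally embedded curve. Let $\mathcal{P}(d,s)$ be the set of partitions of $\{1,\dots,n\}$, where $n=2d+s$, into $d$ blocks of size at least $2$. For $P\in\mathcal{P}(d,s)$, let $\Delta_P(X)\in\dA_d(J^n)$ be the exterior product of the $\Delta_I(X)$, $I\in P$.

\begin{definition}
The curve $X$ is \emph{$(d,s)$-free} if the classes $\Delta_P(X)$, $P\in\mathcal{P}(d,s)$, are linearly independent.
\end{definition}

The norm map of a morphism $X'\to X$ of degree $m$ sends $\Delta_P(X')$ to $m^d\Delta_P(X)$. Hence a curve dominating a $(d,s)$-free curve is $(d,s)$-free.

For a lattice $L$, put $U(L)=\Sym\big(\bigoplus_{s\geq0}\Sym^{s+2}L_\Q\big)$. Each $v\in L$ is a homomorphism $J\to J\otimes L$, and the rule $v^{s+2}\mapsto v_*X_{(s)}$ defines a morphism of algebras
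\[
\Phi_L\colon U(L)\longrightarrow\big(\dA(J\otimes L),*\big),
\]
which is functorial in $L$.

\begin{lemma}\label{lem:polar}
If $X$ is $(d,s)$-free, then $\Phi_L$ is injective in dimension $d$ and level $s$ for every $L$.
\end{lemma}

\begin{proof}
Let $u$ be an element of this bidegree in the kernel. Choose a basis $(v_j)$ of $L$. The kernel is stable under diagonal endomorphisms, so we may assume that $u$ is homogeneous of degree $n_j$ in $v_j$, with $\sum n_j=n=2d+s$. Divide the basis $f_1,\dots,f_n$ of $\Z^n$ into packets of sizes $n_j$, and send $v_j$ to the sum of the $j$-th packet. Let $u'$ be the part of the image of $u$ which has degree one in each $f_i$. It lies in the kernel of $\Phi_{\Z^n}$.

The elements of this multidegree have a basis $(f_P)$ indexed by $\mathcal{P}(d,s)$, where $f_P$ is the product over $I\in P$ of the generators $\prod_{i\in I}f_i$. By the definitions, $\Phi_{\Z^n}(f_P)=\Delta_P(X)/\prod_{I\in P}|I|!$. Thus $u'=0$. The map $\Z^n\to L$ which sends each vector of the $j$-th packet to $v_j$ takes $u'$ to $(\prod n_j!)\,u$, so $u=0$.
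\end{proof}

\subsection{Hodge structures with coefficients}

Let $E\subset\CC$ be a number field. A mixed Hodge structure over $E$ is a rational mixed Hodge structure $V$ with an action of $E$. For each embedding $\tau\colon E\to\CC$, the space $V_\tau=V\otimes_{E,\tau}\CC$ has a Hodge filtration $F$, and morphisms are strict for it. We write $V_\CC$ when $\tau$ is the inclusion. All our variations are subquotients of geometric ones. They are therefore admissible, and their monodromy preserves a lattice. Their cohomology carries mixed Hodge structures compatible with Leray spectral sequences \cite{Sa}.

\begin{lemma}\label{lem:forms}
Let $\bW$ be such a variation on a smooth connected variety $T$, and suppose that $F^{m+1}\bW_\tau=0$. Then $F^{m+j+1}H^j(T,\bW)_\tau=0$. Moreover, taking cohomology classes identifies the closed logarithmic $j$-forms with values in $F^m\bW_\tau$ with $F^{m+j}H^j(T,\bW)_\tau$. In particular, pull-back by a dominant morphism is injective on this subspace.
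\end{lemma}

\begin{proof}
The group $F^pH^j$ is the $j$-th hypercohomology of the subcomplex $F^p$ of the logarithmic de Rham complex of the canonical extension \cite[\S3.11]{Sa}. The terms $\Omega^i(\log)\otimes F^{p-i}$ of this subcomplex vanish for $i<p-m$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $\bW$ be such a variation on a smooth connected variety $\Lambda$ of dimension one. Let $I\subset\bW_\lambda$ be a mixed Hodge substructure stable under a subgroup of finite index of $\pi_1(\Lambda,\lambda)$. Then $I$ extends to a subvariation over a finite \'etale cover of $\Lambda$.
\end{lemma}

\begin{proof}
Let $r=\dim_\Q I$. The subgroup acts by $\pm1$ on the rational line $\bigwedge^rI$, hence trivially on a finite cover. By the theorem of the fixed part \cite[(4.19)]{SZ}, this line extends to a constant subvariation of $\bigwedge^r\bW$. The flat extension of $I$ is the kernel of the exterior product with it.
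\end{proof}

\section{Cycles attached to abelian covers of the line}\label{sec:fermat}

\subsection{Notations}

Let $B_s$ be the affine variety of $s$-tuples $(a_1,\dots,a_s)$ of distinct points of $\PP^1\setminus\{0,1,\infty\}$. Put $a_{s+1}=0$, $a_{s+2}=1$ and $a_{s+3}=\infty$. For $N\geq2$, let $p\colon\cY\to B_s$ be the family of curves obtained from the $x$-line by adjoining $N$-th roots of $x-a_1,\dots,x-a_{s+2}$. Its Galois group is $G=\mu_N^{s+2}$. Let $\cJ$ be its relative Jacobian. We use the $G$-equivariant map
\[
\iota\colon\cY\to\cJ,\qquad y\mapsto |G|\cdot y-x^*(\infty).
\]
On each fibre it is $|G|$ times an Abel--Jacobi map, up to translation.

The characters of $G$ correspond to the vectors $\eps\in(\frac1N\Z/\Z)^{s+3}$ with sum zero. We represent their entries in $[0,1)$ and put $|\eps|=\sum_j\eps_j\in\Z$. The character $\chi_\eps$ is the one by which $G$ acts on the function
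\[
\phi_\eps=\prod_{j=1}^{s+2}(x-a_j)^{\eps_j}.
\]
Let $E\subset\CC$ be a cyclotomic field containing $\mu_N$, and let $\bH_\eps\subset R^1p_*E$ be the eigenspace of $\chi_\eps$. We write $H^{1,0}_\eps$ and $H^{0,1}_\eps$ for the Hodge components of $\bH_{\eps,\CC}$. If $\tau$ acts on $\mu_N$ by the $u$-th power, then $\bH_{\eps,\tau}=\bH_{u\eps,\CC}$. The following facts are classical (see \cite{DM}).

\begin{lemma}\label{lem:ball}
Suppose that $\eps$ has $m>0$ nonzero entries.
\begin{enumerate}
\item We have $\dim H^{1,0}_\eps=m-1-|\eps|$ and $\dim H^{0,1}_\eps=|\eps|-1$.
\item If $m=s+3$ and $|\eps|=2$, the differential $T_{B_s}\to\operatorname{Hom}(H^{1,0}_\eps,H^{0,1}_\eps)$ of the period map is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The rational forms $\omega$ on $\PP^1$ for which $\phi_\eps\omega$ is regular are the sections of a line bundle of degree $m-2-|\eps|$. This gives the first formula. The second follows by conjugation, since $|{-\eps}|=m-|\eps|$. In (2), the transpose of the differential is the multiplication
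\[
H^{1,0}_\eps\otimes H^{1,0}_{-\eps}\longrightarrow H^0\big(\PP^1,K^2(\textstyle\sum_j a_j)\big)=\Omega_{B_s}.
\]
It is injective because $H^{1,0}_{-\eps}$ is a line, and both sides have dimension $s$.
\end{proof}

\begin{definition}
Let $s\geq1$. A system $(\eps^0,\dots,\eps^{s+1})$ of such vectors is \emph{admissible} if
\begin{enumerate}
\item the product of the characters $\chi_i=\chi_{\eps^i}$ is trivial,
\item $|\eps^0|=2$, and $|\eps^i|=1$ for $i\geq1$,
\item all entries $\eps^i_j$ are nonzero, except possibly those with $i=1$ and $2\leq j\leq s$.
\end{enumerate}
\end{definition}

The $s+3$ sums $\sum_i\eps^i_j$ are then positive integers with total $s+3$, so they all equal $1$. Looking at $j=1$, we see that
\begin{equation}\label{eq:nosub}
\text{no nonempty proper subfamily of $(\chi_0,\dots,\chi_{s+1})$ has trivial product.}
\end{equation}

\subsection{The cycle $Z$}\label{subsec:Z}

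Given characters $\chi_0,\dots,\chi_{s+1}$, let $e_\chi$ be the projector of $\CH(\cJ^{s+2})_E$ onto the subspace of the multilinear part on which $(g_0,\dots,g_{s+1})_*$ acts by $\prod\chi_i(g_i)$. Put
\[
Z_\chi=e_\chi(\iota,\dots,\iota)_*[\cY].
\]
On a fibre $Y$, its class modulo algebraic equivalence is a nonzero multiple of $e_\chi\Delta_{\{0,\dots,s+1\}}(Y)$.

We need products of these cycles. For $b=1,\dots,r$, choose integers $s_b\geq1$ and $N_b$, and an admissible system $(\eps^{b,i})_i$ for them. From now on put
\[
s=\sum_b s_b,\qquad B=\prod_b B_{s_b},\qquad \cA=\prod_b\cJ_b^{\,s_b+2},\qquad E=\Q(\mu_{N_1\cdots N_r}).
\]
Let $e$ be the product of the $r$ projectors, and let $Z\in e\CH^c(\cA)_E$ be the exterior product of the $r$ cycles. All these objects are defined over $E$. The projector $e$ kills all the higher direct images of $E(c)$ under $\cA\to B$ except the one of degree $2c-s$, where its image is
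\[
\bV=\Big(\bigotimes_{b,i}\bH_{\eps^{b,i}}^\vee\Big)(-r).
\]
For any smooth variety $T$ mapping to $B$, we therefore have
\[
eH^{2c-s+j}(\cA_T,E(c))=H^j(T,\bV).
\]
In particular, an element of $e\CH^c(\cA_T)_E$ has a Hodge class in $H^s(T,\bV)$.

By Lemma \ref{lem:ball}, the $r$ factors of $\bV_\CC$ with $i=0$ have a line as their $F^0$, and the $s+r$ other factors have $F^0=0$. Hence
\begin{equation}\label{eq:top}
F^{1-s}\bV_\CC=0.
\end{equation}
Put $\mathcal{F}=F^{-s}\bV_\CC$. The bundle $F^{-s-1}/F^{-s}$ has one summand for each $b$. By Lemma \ref{lem:ball}~(2), the Gauss--Manin connection $\nabla$ induces an isomorphism
\begin{equation}\label{eq:KS}
T_B\otimes\mathcal{F}\overset{\simeq}{\longrightarrow}F^{-s-1}\bV_\CC/F^{-s}\bV_\CC.
\end{equation}

\begin{proposition}\label{prop:nonzero}
The class $[Z]\in F^0H^s(B,\bV)_\CC$ is nonzero.
\end{proposition}

\begin{proof}
By the K\"unneth formula we may assume $r=1$. We work with complex coefficients and put $\bH_i=\bH_{\eps^i}$. The part of $H^1(\cJ,\bH_i^\vee)$ on which $m^*$ acts by $m$ is $H^0(B,R^1p_*\CC\otimes\bH_i^\vee)$. Let $\widetilde\alpha_i$ be the class corresponding to the inclusion of $\bH_i$. It lies in $F^0$, and $G$ acts on it by $\chi_i$. The same holds for $\alpha_i=\iota^*\widetilde\alpha_i$. Multiply $[Z]$ by $\widetilde\alpha_0\times\dots\times\widetilde\alpha_{s+1}$ and push forward to $B$. By the projection formula the result is $p_*(\alpha_0\cup\dots\cup\alpha_{s+1})$, so it suffices to show that this class is nonzero.

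For $i\geq1$, the variation $\bH_i$ has pure type $(1,0)$. By Lemma \ref{lem:forms}, $\alpha_i$ is then a logarithmic $1$-form with values in $\bH_i^\vee$. In other words, it lifts each relative form in $H^{1,0}_{\eps^i}$ to a form on $\cY$ with character $\chi_i$. Such a lift is unique, because the difference of two lifts comes from $B$ and is therefore $G$-invariant. Now consider the forms
\[
\omega_i=\phi_{\eps^i}\,d\log\frac{x-a_i}{x}\quad(1\leq i\leq s),\qquad \omega_{s+1}=\phi_{\eps^{s+1}}\,d\log\frac{x-1}{x}.
\]
They are regular on $\cY$. Indeed, $\phi_{\eps^i}$ vanishes along the poles of the logarithmic differential. Near infinity, with $v=1/x$, the form $\omega_i$ is a regular combination of $v^{\eps^i_{s+3}}dv/v$ and the $v^{\eps^i_{s+3}}da_j$, and $\eps^i_{s+3}>0$. So $\omega_i$ is a value of $\alpha_i$.

The $s+1$ functions under the logarithms are algebraically independent, whence $\omega_1\wedge\dots\wedge\omega_{s+1}\neq0$. By Lemma \ref{lem:forms},
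\[
\beta=\alpha_1\cup\dots\cup\alpha_{s+1}\neq0\quad\text{in } H^{s+1}(\cY,\mathbb{U}),\qquad \mathbb{U}=\bigotimes_{i\geq1}\bH_i^\vee.
\]
The group $G$ acts on $\beta$ by the nontrivial character $\chi_0^{-1}$, and it acts trivially on $R^0p_*\CC$ and $R^2p_*\CC$. Thus $\beta$ is a nonzero element of $H^s(B,\bH_{-\eps^0}\otimes\mathbb{U})$. Up to sign, $p_*(\alpha_0\cup\beta)$ is its image under the Poincar\'e isomorphism $\bH_{-\eps^0}\simeq\bH_0^\vee$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $U\to B$ be an unramified morphism, with $U$ smooth of dimension $m$. Let $D\to U$ be a smooth family of curves with two sections $x_1,x_2$. Then $x_1^*=x_2^*$ on $F^{m-s}H^m(D,\bV)_\CC$.
\end{proposition}

\begin{proof}
By \eqref{eq:top} and Lemma \ref{lem:forms}, a class in this space is represented by a closed $m$-form $\gamma$ with values in $\mathcal{F}$. Read the equation $\nabla\gamma=0$ modulo $\mathcal{F}$. By \eqref{eq:KS}, it says that $\eta\wedge\gamma=0$ for every $1$-form $\eta$ coming from $B$. These forms generate $\Omega_U$. Thus, locally on $U$, we have $\gamma=\omega\otimes v$, with $\omega$ a volume form on $U$ and $v$ a section of $\mathcal{F}$ over $D$. Since $\gamma$ is closed, $v$ is constant along the fibres of $D$. Therefore $\gamma$ comes from $U$.
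\end{proof}

\begin{lemma}\label{lem:spread}
Let $T\subset B$ be a smooth irreducible subvariety defined over $\Qb$, and let $a\in T(\CC)$ be generic over $\Qb$. Suppose that $Z_a=0$ in $\dA(\cA_a)\otimes E$. Then there exist, over $\Qb$, an irreducible affine variety $U$ \'etale over $T$, a smooth family of curves $D\to U$ with sections $x_1,x_2$, and a cycle $\Gamma\in e\CH^c(\cA_D)_E$ such that
\[
Z_U=x_1^*\Gamma-x_2^*\Gamma.
\]
\end{lemma}

\begin{proof}
Algebraic equivalence is insensitive to extensions of algebraically closed fields. So the coordinates of $Z_a$ in a $\Q$-basis of $E$ are algebraically trivial over the algebraic closure of $\Qb(T)$. Finitely many algebraic equivalences can be parametrized by a single curve with two marked points: join the two corresponding points in the product of the parameter curves. Now spread out and apply $e$.
\end{proof}

\begin{corollary}\label{cor:geometric}
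If the $s$ coordinates of $a\in B(\CC)$ are algebraically independent, then $Z_a\neq0$ in $\dA(\cA_a)\otimes E$.
\end{corollary}

\begin{proof}
Otherwise, Lemma \ref{lem:spread} for $T=B$ and Proposition \ref{prop:rigid} for $m=s$ give $[Z_U]=0$. This contradicts Proposition \ref{prop:nonzero} and the last assertion of Lemma \ref{lem:forms}.
\end{proof}

\begin{remark}
Take $r=1$ and $N=s+3$, with $\eps^0_j=2/N$ and $\eps^i_j=1/N$ for $i\geq1$. These characters come from the plane curve $y^N=\prod_{j\leq s+2}(x-a_j)$, and we recover the theorem of Voisin \cite{Vo}.
\end{remark}

\section{The tautological ring $R(C;J)$}\label{sec:R}

\subsection{Key-theorem}

We first choose the characters more carefully.

\begin{lemma}\label{lem:choice}
Let $s\geq1$. For every large prime $N$, there are an admissible system with $\eps^1_j=0$ for $2\leq j\leq s$ and an integer $u$ prime to $N$ such that
\[
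|u\eps^1|=2\qquad\text{and}\qquad |u\eps^i|=1\ \text{ for } i\neq1.
\]
\end{lemma}

\begin{proof}
Let $\mathbf{T}$ be the group of matrices $(\eps^i_j)$ with entries in $\mathbb{R}/\Z$, with zero row and column sums, and with $\eps^1_j=0$ for $2\leq j\leq s$. It is a torus, since row $0$ is determined by the other rows. On the open set where all remaining entries are nonzero, the integers $|\eps^i|$ are locally constant. For $k=0,1$, let $O_k$ be the open part of this set where $|\eps^k|=2$ and $|\eps^i|=1$ for $i\neq k$.

Both sets are nonempty. For $O_0$, give the four free entries of $\eps^1$ the value $1/4$, and put $\eps^i_j=(1-\eps^1_j)/(s+2)$ for $i\geq2$ and $\eps^0_j=2(1-\eps^1_j)/(s+2)$. For $O_1$, give them the value $1/2$, and put $\eps^i_j=(1-\eps^1_j)/(s+1)$ for $i\neq1$.

For a large integer $u$, multiplication by $u$ maps $O_0$ onto $\mathbf{T}$. So the open set $O_0\cap u^{-1}(O_1)$ is nonempty, and it contains an $N$-torsion point for every large prime $N$.
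\end{proof}

In \S\ref{subsec:Z}, take the $N_b$ to be distinct large primes and the systems to be those of Lemma \ref{lem:choice}.

\begin{theorem}\label{thm:key}
There is an algebraic number $\lambda\neq0,1$ with the following property. If the first coordinate of $a\in B(\CC)$ is $\lambda$ and its other $s-1$ coordinates are algebraically independent, then $Z_a\neq0$ in $\dA(\cA_a)\otimes E$.
\end{theorem}

\begin{proof}
Let $q\colon B\to\Lambda=B_1$ be the first coordinate. The character $\eps^{1,1}$ is ramified only at $a_1,0,1,\infty$. So the factor $\bH_{\eps^{1,1}}^\vee$ of $\bV$ is the pull-back of a variation $\bL$ of rank two on $\Lambda$, cut out in the homology of a family of curves over $\Lambda$. Write $\bV=q^*\bL\otimes_E\bV'$.

Let $u$ be the integer of Lemma \ref{lem:choice} for $b=1$. Let $\tau$ be the embedding of $E$ which acts by the $u$-th power on $\mu_{N_1}$ and trivially on the other $\mu_{N_b}$. By Lemma \ref{lem:ball} and the count that gave \eqref{eq:top},
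\begin{equation}\label{eq:tau}
F^0\bL_\tau\ \text{is a line subbundle which is not flat},\qquad F^{1-s}\bV'_\tau=0.
\end{equation}

\paragraph{Step $1$: the choice of $\lambda$}
Fix a prime $\ell$ and an embedding $\Qb\subset\CC_\ell$, and let $E_\ell$ be the closure of $E$. A subscript $\ell$ denotes the tensor product with $E_\ell$ over $E$. Shrink $\Lambda$ over $E$, and $B$ accordingly, so that the Betti and $\ell$-adic higher direct images under $\cA\to\Lambda$ are local systems commuting with base change. Put $\bM=R^{s-1}q_*\bV$.

The fibres $B_\lambda$ of $q$ are irreducible and affine of dimension $s-1$, so $R^jq_*\bV=0$ for $j\geq s$. For every connected finite \'etale cover $\Lambda'\to\Lambda$, we thus have $H^s(B\times_\Lambda\Lambda',\bV)=H^1(\Lambda',\bM)$. By Proposition \ref{prop:nonzero} and Lemma \ref{lem:forms},
\begin{equation}\label{eq:class}
0\neq[Z]\in F^0H^1(\Lambda',\bM)_\CC.
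\end{equation}

Consider the class of $Z$ in the continuous \'etale cohomology \cite{Ja88} of $\cA$ over $E$. It vanishes on the geometric fibres of $\cA\to\Lambda$. The Leray spectral sequence therefore gives a class in $H^1(\Lambda_E,\bM_\ell)$, that is, an extension of lisse sheaves
\[
0\longrightarrow\bM_\ell\longrightarrow\bE\longrightarrow E_\ell\longrightarrow0.
\]
By functoriality, its class over $\CC$ is $[Z]$. Its fibre at $\lambda\in\Lambda(E)$ is the $\ell$-adic Abel--Jacobi class $\nu_\lambda\in H^1(E,\bM_{\lambda,\ell})$ of the restriction of $Z$ to $\cA_{B_\lambda}$.

The image of $\pi_1(\Lambda_E)$ acting on a fibre of $\bE\oplus\bL_\ell$ is a compact $\ell$-adic Lie group. By Hilbert's irreducibility theorem for such groups (\cite[\S10.6]{Se}, \cite{Te}), there is a point $\lambda\in\Lambda(E)$ at which $\gal(\Qb/E)$ has this same image. We fix such a $\lambda$. Then:
\begin{enumerate}
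\item[$(*)$] for every finite extension $K/E$, the image of $\gal(\Qb/K)$ in $\operatorname{GL}(\bE_\lambda\oplus\bL_{\lambda,\ell})$ contains the image of a subgroup of finite index of $\pi_1(\Lambda(\CC),\lambda)$.
\end{enumerate}
Suppose that the theorem fails for this $\lambda$. Lemma \ref{lem:spread}, for $T=B_\lambda$, gives $U,D,x_1,x_2,\Gamma$, all defined over a finite extension $K$ of $E$.

\paragraph{Step $2$: the cycle $\Gamma$ is homologically trivial}
Put $H=H^s(D,\bV')$. The class of $\Gamma$ is a Hodge class in $H^s(D,\bV)=\bL_\lambda\otimes_EH$. It defines a morphism $H^\vee\to\bL_\lambda$ of mixed Hodge structures over $E$, whose image we denote by $L$. By \eqref{eq:tau} and Lemma \ref{lem:forms} we have $F^1H_\tau=0$, that is $F^0H^\vee_\tau=H^\vee_\tau$. If $L\neq0$, then $L_\tau$ is therefore the line $F^0\bL_{\lambda,\tau}$.

Now $\bL_\lambda$ is contained in $H_1(A,E)=H_1(A\otimes\mathcal{O}_E,\Q)$ for a Jacobian $A$ defined over $E$. The Hodge substructure $L$ is the homology of an abelian subvariety of $A\otimes\mathcal{O}_E$, and this subvariety is defined over a number field. So $L_\ell$ is stable under an open subgroup of $\gal(\Qb/E)$. By $(*)$ and Lemma \ref{lem:extend}, $L$ extends to a subvariation of $\bL$ on a finite cover of $\Lambda$. If $L\neq0$, this makes $F^0\bL_\tau$ flat, contrary to \eqref{eq:tau}. Hence $L=0$ and $[\Gamma]=0$.

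\paragraph{Step $3$: a Hodge substructure of $\bM_\lambda$}
Put
\[
Q=\operatorname{Coker}\big(x_1^*-x_2^*\colon H^{s-1}(D,\bV)\to H^{s-1}(U,\bV)\big),
\]
and let $I$ be the kernel of the natural map $\bM_\lambda=H^{s-1}(B_\lambda,\bV)\to Q$. It is a mixed Hodge substructure, and $I_\ell$ is stable under $\gal(\Qb/K)$. We claim that
\begin{equation}\label{eq:I}
F^{-1}I_\CC=0.
\end{equation}
Let $\xi\in F^{-1}I_\CC$. By strictness, its pull-back to $U$ is $(x_1^*-x_2^*)\gamma$ for some $\gamma\in F^{-1}H^{s-1}(D,\bV)_\CC$. This vanishes by Proposition \ref{prop:rigid} with $m=s-1$. Then $\xi=0$ by the last assertion of Lemma \ref{lem:forms}.

\paragraph{Step $4$: the class $\nu_\lambda$ vanishes modulo $I$}
By Step 2, $\Gamma$ has an Abel--Jacobi class in $H^1(K,H^{s-1}(D,\bV)_\ell)$. Its image under $x_1^*-x_2^*$ is the Abel--Jacobi class of $Z_U$. So $\nu_\lambda$ maps to zero in $H^1(K,Q_\ell)$.

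The $\ell$-adic cohomology of the smooth variety $\cA_U$ has a Hodge--Tate decomposition, whose terms are the graded pieces of the Hodge filtration on its de Rham cohomology \cite{Ki,Bei12}. This decomposition is functorial, so it is compatible with $e$, whose coefficients lie in $E\subset K$. By \eqref{eq:top} and Lemma \ref{lem:forms}, we have $F^0H^{s-1}(U,\bV)_\CC=0$. Hence the weight $0$ does not occur in $H^{s-1}(U,\bV)\otimes_E\CC_\ell$, and no quotient of $H^{s-1}(U,\bV)_\ell$ has a nonzero Galois invariant vector.

This applies to the cokernel of $(\bM_\lambda/I)_\ell\hookrightarrow Q_\ell$. The induced map on $H^1(K,-)$ is therefore injective, and $\nu_\lambda$ vanishes in $H^1(K,(\bM_\lambda/I)_\ell)$.

\paragraph{Conclusion}
By Step 4, $\gal(\Qb/K)$ preserves $I_\ell$ and fixes a lift of $1\in E_\ell$ to $\bE_\lambda/I_\ell$. By $(*)$, so does a subgroup of finite index of $\pi_1(\Lambda(\CC),\lambda)$. Using Lemma \ref{lem:extend}, we obtain a finite \'etale cover $\Lambda'$ on which $I$ extends to a subvariation $\bI\subset\bM$, and such that $[Z]$ vanishes in $H^1(\Lambda',\bM/\bI)$. So $[Z]$ comes from $H^1(\Lambda',\bI)$, and by strictness from $F^0H^1(\Lambda',\bI)_\CC$. This space is zero by \eqref{eq:I} and Lemma \ref{lem:forms}, which contradicts \eqref{eq:class}.
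\end{proof}

\subsection{Interpretation in terms of tautological rings}

\begin{proposition}\label{prop:free}
Let $S$ have $t$ moduli, and let $d\geq1$ and $0\leq s\leq t+1$. There is a $(d,s)$-free cover of $\PP^1$ unramified outside $S$.
\end{proposition}

\begin{proof}
For each $P\in\mathcal{P}(d,s)$, we construct a cover $X_P$, unramified outside $S$, such that $\Delta_P(X_P)$ is not in the span of the other $\Delta_{P'}(X_P)$. Any cover dominating all the $X_P$ is then $(d,s)$-free. Let $I_1,\dots,I_d$ be the blocks of $P$. Write $|I_b|=s_b+2$, and number the blocks so that $s_b\geq1$ exactly for $b\leq r$.

\paragraph{Step $1$: the curve $X_P$}
If $r\geq1$, apply Theorem \ref{thm:key} to $s_1,\dots,s_r$. By Belyi's theorem \cite{Bely}, there is a finite map $\beta\colon\PP^1\to\PP^1$ over $\Qb$, unramified outside $\{0,1,\infty\}$, which sends $\{0,1,\infty,\lambda\}$ into $\{0,1,\infty\}$. Since $s-1\leq t$, we can choose $s-1$ algebraically independent points of $S$, and a preimage of each under $\beta$. Together with $\lambda$, these preimages form a point $a\in B(\CC)$ to which Theorem \ref{thm:key} applies. Let $Y_1,\dots,Y_r$ be the corresponding curves. If $r=0$, take for $\beta$ the identity.

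For $b>r$, let $Y_b$ be the Fermat curve of odd prime degree $N_b$, where all the primes $N_1,\dots,N_d$ are distinct. Attach to $I_b$ a pair of characters $(\chi,\chi^{-1})$ occurring in $H^1(Y_b)$. This pair also satisfies \eqref{eq:nosub}.

Let $X_P$ be the curve whose function field is the compositum of those of $Y_1,\dots,Y_d$ over $\CC(x)$. The Galois groups $G_b$ have coprime orders, so the group of $X_P$ is $\prod G_b$. The map $\beta\circ x\colon X_P\to\PP^1$ is unramified outside $S$.

\paragraph{Step $2$: the class $\Delta_P$}
Enlarge $E$ so that it contains all the $\mu_{N_b}$. Let
\[
f\colon J(X_P)^{2d+s}\longrightarrow\prod_{b=1}^dJ(Y_b)^{I_b}
\]
be the product of the norm maps, and let $e'$ be the product of the $d$ projectors. Then $e'f_*\Delta_P(X_P)$ is a nonzero multiple of $Z_a\times z_{r+1}\times\dots\times z_d$, where $z_b$ is a $1$-cycle on $J(Y_b)^2$ and the factor $Z_a$ is omitted if $r=0$. The homology class of $z_b$ is the cup product pairing between the eigenspaces of $\chi$ and $\chi^{-1}$, so it is nonzero. Homological and numerical equivalence agree for $1$-cycles, so some divisor has nonzero degree on $z_b$. Intersecting with these divisors and projecting, we obtain a nonzero multiple of $Z_a$. Hence $e'f_*\Delta_P(X_P)\neq0$.

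\paragraph{Step $3$: the other classes}
Let $P'\neq P$. The two partitions have the same number of blocks, so some block $I'$ of $P'$ meets some $I_b$ in a nonempty proper subset. By \eqref{eq:nosub}, there is $g\in G_b$ such that $\prod_{i\in I'\cap I_b}\chi_i(g)\neq1$. Let $g$ act on the factors of $J(X_P)^{2d+s}$ indexed by $I'$, and trivially on the others. This automorphism fixes $\Delta_{P'}(X_P)$, and it multiplies $e'f_*$ by the above scalar. Thus $e'f_*\Delta_{P'}(X_P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:belyi}]
By Proposition \ref{prop:free}, there is a cover $X$, unramified outside $S$, which is $(d,s)$-free for all $d,s\leq t+1$. Any curve $C$ dominating $X$ has the same property. Apply Lemma \ref{lem:polar} with $L=\Z$, and then the Fourier transform. We find that the monomials of level $s\leq t+1$ in the $N^i(w)$ with at most $t+1$ factors are linearly independent.

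For a partition $\mu$ of $s$ with $l$ parts, put $N_\mu=\prod N^{\mu_i+1}(w)$. This class has codimension $s+l$, and every monomial of the same codimension and level has $l\leq t+1$ factors. So the $N_\mu$ form a basis of $R(C;J)_{(s)}/\theta R(C;J)_{(s)}$.

Let $R_g^{\rm Jac}$ be the quotient of $\Q[x_1,x_2,\dots]$ by Polishchuk's relations. By \cite[Introduction]{Po}, the surjection $R_g^{\rm Jac}\to R(C;J)$ is a morphism of finite dimensional $\mathfrak{sl}_2$-modules. The action preserves the level, the raising operator is multiplication by $\pm\theta$, and a class of codimension $p$ and level $s$ has weight $2p-s-g$. In level $s$, the cokernel of the raising operator on $R_g^{\rm Jac}$ is spanned by the monomials lifting the $N_\mu$. So the surjection is bijective on these cokernels. By complete reducibility, it is bijective in level $s$.

Finally, let $M_l\subset R(C;J)_{(s)}$ be the sum of the irreducible submodules whose lowest weight vector has codimension at most $s+l$. The $N_\mu$ with $l$ parts lie in $M_l$. Their images form a basis of the space of lowest weight vectors of $M_l/M_{l-1}$, which have weight $-(g-s-2l)$. This gives the announced basis. The last assertion is the case $\mu=(t+1)$.
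\end{proof}

\section{The tautological ring $R_G(C;J)$}\label{sec:RG}

\subsection{Universal relations}

\begin{proof}[Proof of Theorem \ref{thm:G}]
Choose $S\subset\PP^1(k)$ with $t$ moduli. Covers unramified outside $S$ are defined over $k$. By Proposition \ref{prop:free}, there is thus a curve $X$ over $k$, of positive genus, which is $(d',s)$-free for all $d'\leq d$ and $s\leq t+1$. Embed $W=X^G$ in $J(X)\otimes\Z[G]$, so that $G$ permutes the factors of $W$ through left multiplication on $\Z[G]$.

Let $\mathcal{N}$ be the exterior product, over all factors, of one line bundle of degree one on $X$. A power of $\mathcal{N}$ descends to a very ample bundle on $W/G$. Take the preimage in $W$ of a general one-dimensional linear section of $W/G$ defined over $k$. By Bertini's theorems it is integral, and it meets the locus where $G$ acts freely. Its normalization $C$ is therefore a $G$-curve over $k$.

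The class $c_1(\mathcal{N})^{|G|-1}$ is a positive multiple of the sum of the coordinate axes of $W$. So the induced $\Z[G]$-linear homomorphism $f\colon J(C)\to J(X)\otimes\Z[G]$ satisfies $f_*C=m\sum_{h\in G}h_*X$ for some $m>0$. It follows that
\begin{equation}\label{eq:norm}
f_*\pi_*C_{(s)}=m\sum_{h\in G}(\pi h)_*X_{(s)}\qquad\text{for all }\pi\in\Z[G].
\end{equation}
The norm map $(\Sym^{s+2}\Q[G])_G\to\Sym^{s+2}\Q[G]$ is injective. Hence $m$ times the norm induces an injective morphism of algebras $j\colon U_G\to U(\Z[G])$. Equation \eqref{eq:norm} says that $f_*\circ\Psi_C=\Phi_{\Z[G]}\circ j$. By Lemma \ref{lem:polar}, this is injective in the required range. The surjectivity of $\Psi_C$ is \cite[Theorem 1]{Ri}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Let $X$ be a curve of genus $\gamma\geq1$ which is $(d,s)$-free for all $d,s\leq n$. We take $h_0=\gamma|G|(|G|+1)$.

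\paragraph{Step $1$}
We claim that $C/G$ minus the branch points contains a subsurface of genus $\gamma$, with one boundary component, over which the cover is trivial. We follow the pigeonhole argument of Dunfield and Thurston \cite[\S6]{DT}. In a subsurface of genus $|G|$, choose loops $c_1,\dots,c_{|G|}$, one on each handle, such that every product $c_{i+1}\cdots c_j$ is represented by a simple nonseparating curve. Two of the $|G|+1$ initial products have the same monodromy, so one of these curves has trivial monodromy.

In genus $|G|(|G|+1)$ we thus find $|G|+1$ disjoint handles, each having a standard generator with trivial monodromy. On two of them the other generators have the same monodromy. These two handles span a subsurface of genus two on which the monodromy is cyclic and factors through the intersection number with a primitive homology class. Completing this class to a geometric symplectic basis gives a handle with trivial monodromy. Joining $\gamma$ such handles proves the claim.

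\paragraph{Step $2$}
Pinch the boundary of this subsurface. The $G$-curves of the given type degenerate to a curve of compact type, consisting of a $G$-curve $C'$ and $|G|$ copies of $X$ attached along a free orbit. The Jacobian specializes to $J(C')\times(J(X)\otimes\Z[G])$, and the class of $C$ specializes to $C'+\sum_hh_*X$. A relation which holds for very general $C$ holds on the geometric generic fibre, hence on this specialization. After projection to the second factor we obtain \eqref{eq:norm} with $m=1$, and we conclude as before.
\end{proof}

\subsection{The special case of abelian covers of the line}

\begin{proof}[Proof of Theorem \ref{thm:fermat}]
The curve $Y$ is the fibre of $\cY\to B_s$ at a point with algebraically independent coordinates. Put $E=\Q(\mu_N)$ and $\Delta=\Delta_{\{0,\dots,s+1\}}(Y)$. Consider the $|G|^{s+1}$ tuples of characters $\chi=(\chi_0,\dots,\chi_{s+1})$ with trivial product. Each defines a linear form
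\[
l_\chi\colon(\Sym^{s+2}E[G])_G\to E,\qquad \pi^{s+2}\mapsto\prod_i\chi_i(\pi).
\]
As $\chi$ runs through these tuples up to order, the $l_\chi$ form a basis of the dual space. Only $O(|G|^s)$ tuples have a repeated entry, which gives the estimate for $U_G$.

Let $\delta\colon J(Y)\to J(Y)^{s+2}$ be the diagonal. By the additivity noted in \S\ref{subsec:multi}, for $v\in(\Sym^{s+2}E[G])_G$ we have
\[
e_\chi\delta_*\Psi_Y(v)=l_\chi(v)\,e_\chi\Delta.
\]
So $l_\chi$ vanishes on the kernel of $\Psi_Y$ whenever $e_\chi\Delta\neq0$. It remains to show that $e_\chi\Delta\neq0$ for all but a proportion $O(1/N)$ of the tuples.

The tuples are the $N$-torsion points of the torus of all matrices over $\mathbb{R}/\Z$ with zero row and column sums. Let $O$ be the open set of matrices with nonzero entries such that $|\eps^0|=2$ and $|\eps^i|=1$ for $i\geq1$. It contains the matrix with $\eps^0_j=2/(s+3)$ and $\eps^i_j=1/(s+3)$. By Corollary \ref{cor:geometric} and the action of $\gal(E/\Q)$, we have $e_\chi\Delta\neq0$ as soon as the subgroup generated by $\chi$ meets $O$.

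Fix a real trigonometric polynomial $\varphi$ on the torus which has positive mean and is negative outside $O$. Its mean over the subgroup generated by $\chi$ equals its mean over the torus, unless $\chi$ is killed by one of the finitely many nonzero frequencies of $\varphi$. For large $N$, each such frequency kills a proportion $1/N$ of the tuples. For all remaining tuples, the subgroup meets $O$.
\end{proof}

\subsection{Outlooks}

We have not proved the vanishing \eqref{BB}. Beyond level $t+1$, the two invariants used here are identically zero, because an affine variety of dimension $t$ has no cohomology in degree greater than $t$. Our curves also have very large genus compared with the level. We therefore do not settle Polishchuk's conjecture \cite{Po}, which concerns all levels in a fixed genus, nor do we describe $R_G(C;J)$ for an arbitrary given $G$-curve. Finally, it is natural to ask whether Theorem \ref{thm:belyi} holds for the \'etale covers of any hyperbolic curve with $t$ moduli. Our proof depends on eigenspaces of pure type $(1,0)$, which abelian covers do not provide when the base has positive genus.

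\end{document}
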